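\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\def\div{\operatorname{div}}
\def\RR{\mathbb{R}}
\def\WW{\mathbb{W}}
\def\QQ{\mathbb{Q}}
\def\la{\langle}
\def\ra{\rangle}
\def\dt{\partial_t}
\def\ddt{\frac{d}{dt}}
\def\eps{\varepsilon}
\def\A{\mathcal{A}}
\def\B{\mathcal{B}}
\def\C{\mathcal{C}}
\def\D{\mathcal{D}}
\def\F{\mathcal{F}}
\def\G{\mathcal{G}}
\def\K{\mathcal{K}}
\def\N{\mathcal{N}}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\title[Uniqueness and non-uniqueness for the Cahn-Hilliard equation]{Sharp uniqueness and non-uniqueness results for the three-dimensional Cahn-Hilliard equation with concentration dependent mobility}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

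\begin{abstract}
We show that weak solutions of the three-dimensional Cahn-Hilliard equation with non-degenerate mobility are in general not unique. For every non-constant mobility that is constant outside a compact interval, and for every $s<3/2$, a dense set of initial values in $H^s$ gives rise to two different weak solutions. In the opposite direction, we prove a stability estimate that needs no extra regularity of the time derivative, a weak-strong uniqueness principle with optimal exponents, and short-time uniqueness of weak solutions for all initial values in $H^{3/2}$.
\end{abstract}

\maketitle

\section{Motivation}

Phase separation in a binary mixture is commonly described by the Cahn-Hilliard system
\begin{alignat}{2}
\dt\phi&=\div(b(\phi)\nabla\mu) \qquad &&\text{in }\Omega,\ t>0,\label{eq:ch1}\\
\mu&=-\gamma\Delta\phi+f'(\phi) &&\text{in }\Omega,\ t>0,\label{eq:ch2}
\end{alignat}
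for the phase fraction $\phi$ and the chemical potential $\mu$. We consider mobilities $b$ that are bounded from above and below by positive constants. The dissipation of the energy $\int_\Omega\frac\gamma2|\nabla\phi|^2+f(\phi)$ then yields global weak solutions, and it is natural to ask whether they are determined by their initial values.

For constant mobility this is classical. For variable mobility and logarithmic potential, Barrett and Blowey \cite{BB} obtained uniqueness in three dimensions under the conditions $\dt\phi\in L^{8/5}(L^2)$, $\phi\in L^8(H^2)$ and $\mu\in L^{8/3}(H^1)$. Brunk, Egger, Habrich and Luk\'a\v{c}ov\'a-Medvi\v{d}ov\'a \cite{BEHL} treated potentials of quartic growth in the periodic setting. The basis of their error analysis is a relative energy estimate \cite[Theorem~5]{BEHL} for comparison functions with $\dt\hat\phi\in L^1(L^2)$. It implies weak-strong uniqueness if in addition $\hat\mu\in L^2(W^{1,3})$ \cite[Theorem~7]{BEHL}, and hence uniqueness for initial values in $H^2$, in three dimensions for a short time. Later, Conti, Galimberti, Gatti and Giorgini \cite{CGGG} proved that in two dimensions all weak solutions are unique. In three dimensions, uniqueness of weak solutions has been established for a relaxed model \cite{CGGGR}, but for \eqref{eq:ch1}--\eqref{eq:ch2} the question has, to our knowledge, remained open.

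In this paper we work in three dimensions, in the setting of \cite{BEHL}, and determine the threshold for uniqueness. We first remove the condition on $\dt\hat\phi$ from the stability estimate. Weak-strong uniqueness then holds as soon as
\begin{align}\label{eq:crit}
\nabla\hat\mu\in L^q(0,T;L^p(\Omega)),\qquad \frac4q+\frac3p=3,\qquad 2\le p\le3,
\end{align}
and we deduce short-time uniqueness for all initial values in $H^{3/2}$. Our main result, Theorem~\ref{thm:main}, shows that these statements are sharp. For a large class of mobilities, including cut-off mobilities such as $b(s)=10^{-3}+(1-s^2)_+^3$, and for every admissible potential, uniqueness fails for a dense set of initial values in $H^s$, $s<3/2$. No forcing is used, and the two solutions miss \eqref{eq:crit} only in that $L^q$ is replaced by weak $L^q$.

To prove this, we construct two self-similar solutions $U(x/t^{1/4})$ of the principal part of the equation with the same initial value, and then transfer them to the periodic problem. This general strategy is due to Jia and \v{S}ver\'ak \cite{JS} for the Navier-Stokes equations. See \cite{ABC,HWY} for localization arguments in that context, and \cite{CDNW,DS,GGM} for other parabolic equations. The new ingredient is the mechanism that produces two profiles. Solutions of the biharmonic heat equation overshoot their initial values, and we arrange that only a very flat top of the overshoot meets the range in which $b$ varies. The flux through this thin set acts back on the height of the top. In a singular limit, the feedback reduces to a scalar equation with several solutions.

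Section~\ref{sec:2} fixes the notation and the assumptions, and Section~\ref{sec:3} contains the stability and uniqueness results. The self-similar solutions are constructed in Section~\ref{sec:4} and localized in Section~\ref{sec:5}, where the main theorem is stated and proved. We close with a short discussion. Some elementary properties of the biharmonic heat kernel are verified in the appendix.

\section{Notation and preliminary results}\label{sec:2}

Let $\Omega=(-\frac12,\frac12)^3$. All functions on $\Omega$ are periodic. We write $\|\cdot\|_{k,p}$ and $\|\cdot\|_s$ for the norms of $W^{k,p}$ and $H^s$, and $L^q(X)$ for $L^q(0,T;X)$. As in \cite{BEHL}, we assume that
\begin{itemize}
\item[(A1)] $\gamma>0$ is constant;
\item[(A2)] $b\in C^2(\RR)$, $0<b_1\le b\le b_2$, and $b'$, $b''$ are bounded;
\item[(A3)] $f\in C^4(\RR)$, $f$ and $f''$ are bounded from below, and $|f^{(k)}(s)|\le C(1+|s|^{4-k})$ for $0\le k\le4$.
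\end{itemize}
For the non-uniqueness result we further require that
\begin{itemize}
\item[(A4)] $b$ is not constant, and either $b$ is constant on each of the two components of the complement of a compact interval, or $b$ is constant on a half-line and exceeds this constant somewhere.
\end{itemize}
A weak solution is a pair $(\phi,\mu)\in\WW\times\QQ$, where
\[
\WW=L^2(H^3)\cap H^1(0,T;H^{-1})\subset C([0,T];H^1),\qquad \QQ=L^2(H^1),
\]
which satisfies \eqref{eq:ch1}--\eqref{eq:ch2} in the sense of distributions. We recall the following from \cite[Lemma~1]{BEHL}.

\begin{lemma}\label{lem:weak}
Let (A1)--(A3) hold. For every $\phi_0\in H^1$ and $T>0$ there is a weak solution with $\phi(0)=\phi_0$. Every weak solution conserves mass and dissipates energy, and its norms in $L^\infty(H^1)\cap L^2(H^3)$ are bounded in terms of $\|\phi_0\|_1$ and $T$.
\end{lemma}

In particular, every weak solution can be continued for all times. We also need a quantitative form of the local existence of regular solutions.

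\begin{lemma}\label{lem:strong}
Let (A1)--(A3) hold, $\phi_0\in H^2$ and $X\ge1+\|\phi_0\|_2$. There are $c,C>0$, depending only on the coefficients and on a bound for $\|\phi_0\|_1$, and a weak solution with $\phi(0)=\phi_0$, such that
\[
\|\phi(t)\|_2\le CX,\qquad \|\nabla\mu\|_{L^{8/3}(0,t;L^2)}\le CXt^{1/8}\qquad\text{for }t\le cX^{-8}.
\]
\end{lemma}

\begin{proof}
We use Fourier-Galerkin approximations, which are bounded in $L^\infty(H^1)$ by the energy law, and omit their index. Let $x(t)=1+\|\phi(t)\|_2$. Agmon's inequality gives $\|\phi\|_{0,\infty}\le Cx^{1/2}$, so $\|f'(\phi)\|_2\le Cx^{5/2}$. Testing with $\Delta^2\phi$ yields
\begin{align*}
\tfrac12\ddt\|\Delta\phi\|_0^2+\gamma b_1\|\Delta^2\phi\|_0^2
&\le C\big(\|\nabla\phi\|_{0,6}\|\nabla\Delta\phi\|_{0,3}+x\|f'(\phi)\|_2\big)\|\Delta^2\phi\|_0\\
&\le Cx^{5/4}\|\Delta^2\phi\|_0^{7/4}+Cx^{7/2}\|\Delta^2\phi\|_0
\le\tfrac{\gamma b_1}2\|\Delta^2\phi\|_0^2+Cx^{10}.
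\end{align*}
On $(0,cX^{-8})$, the norms of $\phi$ in $L^\infty(H^2)$ and $L^2(H^4)$, and therefore in $L^4(H^3)$, are thus at most $CX$. Since $\|\nabla\mu\|_0\le C\|\phi\|_3$, H\"older's inequality gives the second bound. Both bounds pass to the Galerkin limit.
\end{proof}

The next observation will be used three times.

\begin{lemma}\label{lem:inv}
Let $\Pi$ be a linear operator on an $L^2$ space with $\|\Pi G\|^2\le\operatorname{Re}\la G,\Pi G\ra$ for all $G$, and let $a$ be a measurable function with $b_1\le1+a\le b_2$. Then $I+a\Pi$ is invertible, and the inverse is bounded in terms of $b_1$ and $b_2$.
\end{lemma}

\begin{proof}
The assumption means that $\|2\Pi-I\|\le1$. We have
\[
I+a\Pi=(1+\tfrac a2)\big(I+\tfrac a{2+a}(2\Pi-I)\big),
\]
and $|a/(2+a)|$ is bounded by a constant less than one. A Neumann series gives the claim.
\end{proof}

\section{A stability estimate and uniqueness}\label{sec:3}

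Given a weak solution $(\phi,\mu)$ and any pair $(\hat\phi,\hat\mu)\in\WW\times\QQ$, we define the residuals of \cite{BEHL},
\[
\hat r_1=\dt\hat\phi-\div(b(\phi)\nabla\hat\mu),\qquad \hat r_2=\hat\mu+\gamma\Delta\hat\phi-f'(\hat\phi).
\]

\subsection{Stability}

On bounded sets of $H^1$, the relative energy of \cite{BEHL} is equivalent to the squared $H^1$ distance. The following result therefore extends \cite[Theorem~5]{BEHL} to all $\hat\phi\in\WW$.

\begin{theorem}\label{thm:stab}
Let (A1)--(A3) hold. Then
\begin{multline}\label{eq:stab}
\|\phi-\hat\phi\|_{L^\infty(H^1)}^2+\|\phi-\hat\phi\|_{L^2(H^3)}^2+\|\mu-\hat\mu\|_{L^2(H^1)}^2\\
\le C\Big(\|\phi(0)-\hat\phi(0)\|_1^2+\int_0^T\|\hat r_1\|_{-1}^2+\|\hat r_2\|_1^2\,dt\Big),
\end{multline}
where $C$ depends on the coefficients and on bounds for $T$, $\|\phi\|_{L^\infty(H^1)}$, $\|\hat\phi\|_{L^\infty(H^1)}$ and $\|\hat\phi\|_{L^2(H^2)}$. If \eqref{eq:crit} holds, then $\hat r_1$ may be replaced by $\tilde r_1=\dt\hat\phi-\div(b(\hat\phi)\nabla\hat\mu)$, and $C$ depends in addition on a bound for $\|\nabla\hat\mu\|_{L^q(L^p)}$.
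\end{theorem}

\begin{proof}
Let $e=\phi-\hat\phi$ and $n=f'(\phi)-f'(\hat\phi)-\hat r_2$. Then
\[
\mu-\hat\mu=-\gamma\Delta e+n,\qquad \dt e=\div(b(\phi)\nabla(\mu-\hat\mu))-\hat r_1 .
\]
Testing with $e-\Delta e\in L^2(H^1)$ and using Young's inequality, we find
\[
\ddt\|e\|_1^2+c\|e\|_3^2\le C\big(\|e\|_1^2+\|n\|_1^2+\|\hat r_1\|_{-1}^2\big).
\]
By (A3), H\"older's inequality and $H^1\subset L^6$,
\begin{align*}
\|f'(\phi)-f'(\hat\phi)\|_1
&\le C\big\|(1+\phi^2+\hat\phi^2)(|e|+|\nabla e|)\big\|_0+C\big\|(1+|\phi|+|\hat\phi|)\,e\,\nabla\hat\phi\big\|_0\\
&\le C\|e\|_2+C\|\hat\phi\|_2\|e\|_1 .
\end{align*}
We absorb the first term by means of $\|e\|_2^2\le\|e\|_1\|e\|_3$. Gronwall's lemma, with the integrable factor $1+\|\hat\phi\|_2^2$, then bounds $e$. The bound for $\mu-\hat\mu$ follows from the formula above.

For the second assertion, let $1/r=1/2-1/p$ and $\vartheta=(3/p-1)/2\in[0,1/4]$, so that $q=2/(1-\vartheta)$. The Gagliardo-Nirenberg inequality gives
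\begin{align*}
\|\hat r_1-\tilde r_1\|_{-1}^2\le C\|e\|_{0,r}^2\|\nabla\hat\mu\|_{0,p}^2
&\le C\|e\|_1^{2-2\vartheta}\|e\|_3^{2\vartheta}\|\nabla\hat\mu\|_{0,p}^2\\
&\le\eps\|e\|_3^2+C_\eps\|\nabla\hat\mu\|_{0,p}^q\|e\|_1^2
\end{align*}
for every $\eps>0$, and Gronwall's lemma applies again.
\end{proof}

\subsection{Uniqueness}

The first consequence is immediate.

\begin{theorem}\label{thm:ws}
Let (A1)--(A3) hold and let $(\hat\phi,\hat\mu)$ be a weak solution satisfying \eqref{eq:crit}. Then it is the only weak solution with initial value $\hat\phi(0)$. If $b$ is constant, condition \eqref{eq:crit} is not needed.
\end{theorem}

For the second we split the initial value into a smooth part and a small part, in the spirit of Calder\'on \cite{Cal}.

\begin{theorem}\label{thm:32}
Let (A1)--(A3) hold and $\phi_0\in H^{3/2}$. Then there is $T_0>0$ such that all weak solutions with initial value $\phi_0$ coincide on $[0,T_0]$.
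\end{theorem}

\begin{proof}
Let $\varphi_j$ be the truncation of the Fourier series of $\phi_0$ at frequency $2^j$, and set
\[
t_j=2^{-4j},\qquad \eps_j=2^{-j/2}(1+\|\varphi_j\|_2)+2^{j/2}\|\phi_0-\varphi_j\|_1 .
\]
Then $\sum_{j\ge0}\eps_j^2\le C(1+\|\phi_0\|_{3/2}^2)$. Let $(\phi,\mu)$ be any weak solution with $\phi(0)=\phi_0$. In what follows $j\ge j_0$, and $j_0$ and all constants depend only on $\phi_0$ and the coefficients.

Lemma~\ref{lem:strong} with $X=2^{j/2}\eps_j$ yields a solution $(\hat\phi,\hat\mu)$ on $(0,t_j)$ with $\hat\phi(0)=\varphi_j$, $\|\hat\phi\|_{L^\infty(H^2)}\le C2^{j/2}\eps_j$ and $\|\nabla\hat\mu\|_{L^{8/3}(L^2)}\le C$. By Theorem~\ref{thm:stab} and interpolation,
\[
\|\phi-\hat\phi\|_{L^4(0,t_j;H^2)}\le C2^{-j/2}\eps_j .
\]
Hence $\|\phi(t')\|_2\le C2^{j/2}\eps_j$ for some $t'\in(0,t_j)$. We apply Lemma~\ref{lem:strong} once more, starting at $t'$. Since $\eps_j$ is small, the resulting solution obeys the bounds of the lemma up to time $t'+16t_j>t_{j-1}$. By Theorem~\ref{thm:ws} it equals $\phi$ there. Consequently
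\[
\|\nabla\mu\|_{L^{8/3}(t_j,t_{j-1};L^2)}\le C\eps_j .
\]
Summation over $j>j_0$ gives \eqref{eq:crit} with $p=2$ on $(0,t_{j_0})$, and Theorem~\ref{thm:ws} applies.
\end{proof}

\section{Self-similar solutions}\label{sec:4}

From now on we assume (A1)--(A4). After replacing $\phi$ by $-\phi$ if necessary and rescaling time, we may suppose that $\gamma=1$, that $b=1$ on a half-line $(-\infty,c_*]$, and that the function
\begin{align}\label{eq:m}
m(v)=1-1/b(c_*+v)
\end{align}
either is positive somewhere, or is non-positive, non-zero and compactly supported. Note that $m(v)=0$ for $v\le0$.

The function $u(x,t)=U(x/t^{1/4})$ solves $\dt u+\div(b(u)\nabla\Delta u)=0$ in $\RR^3$ if
\begin{align}\label{eq:profile}
\div(b(U)\nabla\Delta U)=\tfrac14\,y\cdot\nabla U .
\end{align}
A \emph{conical datum} is a function $u^0\in C^\infty(\RR^3\setminus\{0\})$ that is homogeneous of degree zero. Its \emph{linear profile} is $V=e^{-\Delta^2}u^0$, which solves \eqref{eq:profile} with $b$ replaced by $1$. We call $U\in C^4(\RR^3)$ an \emph{admissible profile} for $u^0$ if it solves \eqref{eq:profile} and if, outside some ball, $U\le c_*-1$ and $U-V$ is smooth and rapidly decreasing together with all its derivatives. The aim of this section is the following result.

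\begin{theorem}\label{thm:profiles}
There is a conical datum with two different admissible profiles.
\end{theorem}

\subsection{Auxiliary results}

The kernel of $e^{-t\Delta^2}$ on $\RR^3$ is $P(x,t)=t^{-3/4}\Gamma_3(|x|/t^{1/4})$, where
\[
\Gamma(r)=\frac1{2\pi}\int_\RR e^{ir\xi-\xi^4}d\xi,\qquad \Gamma_3(r)=-\frac{\Gamma'(r)}{2\pi r}.
\]
Let $S(r)=2\int_0^r\Gamma$. For a unit vector $\nu$, the operator $e^{-\Delta^2}$ maps $\operatorname{sign}(\nu\cdot x)$ to $S(\nu\cdot y)$. The next lemma is proved in the appendix.

\begin{lemma}\label{lem:kernel}
There are $0<r_0<r_*$ with the following properties.
\begin{itemize}
\item[(a)] $S$ attains its maximum $M$ only at $r_*$, $M>1=S(\infty)$, and $S''(r_*)<0<S'''(r_*)$.
\item[(b)] $S''$ attains its minimum only at $r_0$, and $S''(r_0)<0<S''''(r_0)$.
\item[(c)] $\Gamma_3'<0$ on $(0,r_*]$.
\end{itemize}
\end{lemma}

For a vector field $F\in L^2(\RR^3)^3$ supported in a ball $\{|z|\le R\}$ we define
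\[
\G F(y)=\int\K(y,z)\cdot F(z)\,dz,\qquad \K(y,z)=-\int_0^1\nabla P(y-s^{1/4}z,1-s)\,ds .
\]

\begin{lemma}\label{lem:green}
(a) For $|z|\le R$ and every $N$ one has $|\K(y,z)|\le C_{N,R}(1+|y|)^{-N}$. Moreover,
\[
\K(y,z)=k(|y-z|)\frac{y-z}{|y-z|}+\K_1(y,z)
\]
with continuous functions $k$ on $[0,\infty)$ and $\K_1$ on $\RR^3\times\RR^3$. We have $\K_1(re_1,re_1)=\kappa(r)e_1$ with $\kappa(r_*)>0$.

(b) The function $W=\G F$ belongs to $H^3(\RR^3)$ and solves
\begin{align}\label{eq:W}
\Delta^2W-\tfrac14\,y\cdot\nabla W=-\div F .
\end{align}
For $|y|\ge2R+1$ it is smooth and rapidly decreasing together with all its derivatives. The operator $\Pi F=-\nabla\Delta W$ satisfies
\begin{align}\label{eq:Pi}
\|\Pi F\|_0^2\le\la F,\Pi F\ra,\qquad \|\Pi F-\nabla\Delta^{-1}\div F\|_0\le C_R\|F\|_{0,1}.
\end{align}
\end{lemma}

\begin{proof}
(a) We have $-\int_0^1\nabla P(x,t)\,dt=k(|x|)x/|x|$ with $k(r)=-4\int_r^\infty\Gamma_3'(s)\,ds/s$. This function is bounded and continuous because $\Gamma_3'(s)=O(s)$. The integrand of the remainder $\K_1$ is bounded by
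\[
\|\nabla^2P(\cdot,1-s)\|_{0,\infty}\,(1-s^{1/4})|z|\le C|z|(1-s)^{-1/4},
\]
so $\K_1$ is continuous, and bounded for $|z|\le R$. For $|y|\ge2R+1$ we have $|y-s^{1/4}z|\ge|y|/2$, which gives the decay of $\K$ and of its $y$-derivatives. Finally,
\[
\kappa(r)=-\int_0^1\Gamma_3'\Big(r\,\frac{1-s^{1/4}}{(1-s)^{1/4}}\Big)\frac{ds}{1-s}.
\]
The argument of $\Gamma_3'$ lies in $(0,r)$, so $\kappa(r_*)>0$ by Lemma~\ref{lem:kernel}(c).

(b) By density we may take $F$ smooth. Then $W$ is a Schwartz function. By Duhamel's formula, $w(x,t)=W(x/t^{1/4})$ solves $\dt w+\Delta^2w=-\div(t^{-3/4}F(x/t^{1/4}))$, which is \eqref{eq:W}. Testing with $-\Delta W$ gives
\[
\tfrac18\|\nabla W\|_0^2+\|\Pi F\|_0^2=\la F,\Pi F\ra .
\]
Furthermore, $\Pi F-\nabla\Delta^{-1}\div F=-\frac14\nabla\Delta^{-1}(\div(yW)-3W)$. Its $L^2$ norm is at most $C(\|yW\|_0+\|W\|_{0,6/5})$, and hence at most $C_R\|F\|_{0,1}$ by (a).
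\end{proof}

\subsection{Linear profiles with a flat maximum}

We write $y=(y_1,y')\in\RR\times\RR^2$.

\begin{lemma}\label{lem:flat}
Let $\ell_0,\Lambda_0>0$. There are $r,J,\alpha_1,\alpha_3>0$ and $\alpha_2\in\RR$ with
\[
\Lambda:=\frac{\pi\kappa(r)J}{\alpha_3\sqrt{\alpha_1}}\ge\Lambda_0,
\]
and, for small $\delta>0$, linear profiles $V_\delta$ of conical data and numbers $r_\delta\to r$ with the following properties. Let $Y_\delta(z)=(r_\delta+\delta^2z_1,\delta z')$ and $Q_\delta=-V_\delta\circ Y_\delta$. Then, locally uniformly as $\delta\to0$,
\begin{align}\label{eq:Q}
Q_\delta\to Q:=\alpha_1(z_1-\alpha_2|z'|^2)^2+(\alpha_3|z'|^2-\ell_0)^2,\qquad \delta^4(\nabla\Delta V_\delta)\circ Y_\delta\to Je_1,
\end{align}
and with $c,C>0$ independent of $\delta$,
\begin{align}\label{eq:coerc}
Q_\delta(z)\ge c\min\{|z|,\delta^{-4}\}-C\qquad\text{for all }z\in\RR^3 .
\end{align}
\end{lemma}

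\begin{proof}
\emph{Step 1: a smoothed step.} Fix a radial probability density $\varrho\in C_c^\infty(\RR^2)$ with $\int\zeta_1^2\varrho\,d\zeta=1$. For $\eta>0$, the function $\int\operatorname{sign}(x_1+\eta\zeta\cdot x')\varrho\,d\zeta$ is a conical datum, since it is a smooth function of $x_1/(\eta|x'|)$ that equals $\pm1$ near the $x_1$-axis. Its linear profile is
\[
U_\eta(y)=\int S\Big(\frac{y_1+\eta\,\zeta\cdot y'}{\sqrt{1+\eta^2|\zeta|^2}}\Big)\varrho(\zeta)\,d\zeta .
\]
This expression is bounded, axisymmetric, smooth in $(y,\eta)$ and even in $\eta$. With $\alpha=-S''(r_*)/2>0$, we have $U_\eta(r_*,y')=M-\alpha\eta^2|y'|^2+O(\eta^4)$ for bounded $y'$.

By Lemma~\ref{lem:kernel}(a), $M-S(s)\ge c\min\{1,(s-r_*)^2\}$. Moreover, $|y_1-r_*+\eta\zeta\cdot y'|\ge c(|y_1-r_*|+\eta|y'|)$ on a set of $\zeta$ whose $\varrho$-measure is bounded from below. Hence
\begin{align}\label{eq:lower}
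M-U_\eta(y)\ge c\min\{1,(y_1-r_*)^2+\eta^2|y'|^2\}-C\eta^4\qquad\text{on }\RR^3 .
\end{align}

\emph{Step 2: a degenerate maximum.} Let $\nu=(1-r_0^2/r_*^2)^{1/2}$ and choose a rotation $O$ with $(Oy)_1=(r_0/r_*)y_1+\nu y_2$. Let $\tilde U_\eta$ be the average of $U_\eta\circ O$ over all rotations about the $y_1$-axis. It is again the linear profile of a conical datum. Writing $\ell=|y'|^2$, we have
\[
\tilde U_0(r_*,y')=\frac1{2\pi}\int_0^{2\pi}S(r_0+\nu\sqrt\ell\cos\vartheta)\,d\vartheta=S(r_0)-\alpha_0\ell+E(\ell),
\]
where $\alpha_0=-\nu^2S''(r_0)/4>0$. By Lemma~\ref{lem:kernel}(b) and Taylor's formula, $E(\ell)/\ell^2$ extends to a positive continuous function on $[0,\infty)$.

For $\lambda$ near $\lambda_*=\alpha/\alpha_0$, consider
\[
U_{\eta,\lambda}=U_\eta-\lambda\eta^2\tilde U_\eta .
\]
Choose $\rho_0>0$ such that $S''<0$ on $[r_*-\rho_0,r_*+\rho_0]$. By \eqref{eq:lower}, there is $R_0$ such that, for small $\eta$,
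\begin{align}\label{eq:box}
U_{\eta,\lambda}\le U_{\eta,\lambda}(r_*,0)-\eta^2\qquad\text{outside }Z=\{|y_1-r_*|\le\rho_0,\ |y'|\le R_0\}.
\end{align}
In $Z$, the function $U_{\eta,\lambda}$ is strictly concave in $y_1$. The implicit function theorem gives
\begin{align}\label{eq:ridge}
U_{\eta,\lambda}(y)=h(\ell)-A(y)(y_1-\xi(\ell))^2,\qquad A\ge c>0,
\end{align}
where $h$, $\xi$ and $A$ depend smoothly on their arguments and on $(\eta,\lambda)$, and are even in $\eta$. For $\eta=0$ we have $h=M$ and $\xi=r_*$. Thus $h=M-\eta^2\Psi(\ell,\eta,\lambda)$ with $\Psi$ smooth and
\[
\Psi(\ell,0,\lambda)=\lambda S(r_0)+(\alpha-\lambda\alpha_0)\ell+\lambda E(\ell).
\]
By the implicit function theorem, there are $\lambda_\eta\to\lambda_*$ with $\partial_\ell\Psi(0,\eta,\lambda_\eta)=0$. For $\lambda=\lambda_\eta$ and small $\eta>0$ we then have $\partial_\lambda\partial_\ell h(0)\neq0$ and
\[
h(0)-h(\ell)\ge c\eta^2\ell^2\ \text{ on }[0,R_0^2],\qquad h(0)-h(\ell)=\alpha_3^2\ell^2+O(\ell^3),
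\]
where $0<\alpha_3\le C\eta$.

For this $\lambda$, put $r=\xi(0)$, $\alpha_1=A(re_1)$ and $\alpha_2=\xi'(0)$. By symmetry, $\nabla\Delta U_{\eta,\lambda_\eta}(re_1)=Je_1$ for some $J\in\RR$. As $\eta\to0$,
\[
r\to r_*,\qquad \alpha_1\to\alpha,\qquad J\to S'''(r_*)>0,\qquad \kappa(r)\to\kappa(r_*)>0,\qquad \alpha_3\to0 .
\]
We can therefore fix $\eta$ such that $\Lambda\ge\Lambda_0$.

\emph{Step 3: unfolding.} Now let $\lambda=\lambda_\eta+\delta^2\lambda_1$, where $\lambda_1$ is defined by $\lambda_1\partial_\lambda\partial_\ell h(0)=2\alpha_3\ell_0$ at $\lambda_\eta$. With $h$ and $\xi$ taken at the new value of $\lambda$, set
\[
V_\delta=\delta^{-4}(U_{\eta,\lambda}-h(0))-\ell_0^2,\qquad r_\delta=\xi(0).
\]
Then
\[
h(0)-h(\ell)=\alpha_3^2\ell^2-2\alpha_3\ell_0\delta^2\ell+O(\ell^3+\delta^2\ell^2+\delta^4\ell),
\]
and inserting $y=Y_\delta(z)$ into \eqref{eq:ridge} gives \eqref{eq:Q}. Moreover, $h(0)-h(\ell)\ge c\ell^2-C\delta^2\ell$ and $|\xi(\ell)-\xi(0)|\le C\ell$ on $[0,R_0^2]$. This yields $Q_\delta(z)\ge c|z|-C$ if $Y_\delta(z)\in Z$. Otherwise $Q_\delta(z)\ge\eta^2\delta^{-4}$ by \eqref{eq:box}.
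\end{proof}

\subsection{Proof of Theorem~\ref{thm:profiles}}

\emph{Step 1: a scalar equation.} With $m$ from \eqref{eq:m}, let
\[
\Phi(\sigma)=\int_\RR\int_{-\ell_0}^\infty m(\sigma-s_1^2-s_2^2)\,ds_2\,ds_1 .
\]
Then $\Phi(\sigma)=\pi\int_0^\sigma m$ for $\sigma\le\ell_0^2$. If $m(v)>0$ for some $v$, we choose $\ell_0^2>v$, so that $\Phi'(v)>0$. Otherwise we choose $\ell_0$ with $\operatorname{supp}m\subset[0,\ell_0^2]$, and polar coordinates show that
\[
\Phi(\ell_0^2)=\pi\int m<\frac\pi2\int m=\lim_{\sigma\to\infty}\Phi(\sigma).
\]
In both cases there are $\sigma_2<\sigma_3$ with $\Phi(\sigma_2)<\Phi(\sigma_3)$.

We apply Lemma~\ref{lem:flat} with $\Lambda_0$ so large that $j(\sigma)=\sigma-\Lambda\Phi(\sigma)$ satisfies $j(\sigma_2)>j(\sigma_3)$. Choose $\sigma_0$ strictly between these two values, and $\sigma_1<\min\{0,\sigma_0,\sigma_2\}$. Then
\begin{align}\label{eq:signs}
j(\sigma_1)<\sigma_0,\qquad j(\sigma_2)>\sigma_0,\qquad j(\sigma_3)<\sigma_0 .
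\end{align}
The substitution $s_1=\sqrt{\alpha_1}(z_1-\alpha_2|z'|^2)$, $s_2=\alpha_3|z'|^2-\ell_0$ shows that
\begin{align}\label{eq:PhiQ}
\kappa(r)J\int_{\RR^3}m(\sigma-Q(z))\,dz=\Lambda\Phi(\sigma).
\end{align}

\emph{Step 2: a fixed point problem.} We look for profiles of the form
\begin{align}\label{eq:ansatz}
U=c_*+\sigma_0+V_\delta+\G F,\qquad F=(b(U)-1)\nabla\Delta U .
\end{align}
By \eqref{eq:W}, such a function solves \eqref{eq:profile}. Throughout, $\delta$ is small. By \eqref{eq:coerc}, there is a ball $B_0$ centred at $0$ outside of which $Q_\delta,Q\ge\sigma_3+1$.

We identify a field $F$ supported in $Y_\delta(B_0)$ with $\tilde F=\delta^4F\circ Y_\delta\in L^2(B_0)^3$; note that $\det DY_\delta=\delta^4$. Let $\Pi_\delta\tilde F=\delta^4(\Pi F)\circ Y_\delta|_{B_0}$. This operator inherits the first inequality in \eqref{eq:Pi}. By the second one, it differs by $O(\delta^2)$ in norm from the restriction to $B_0$ of the Fourier multiplier with symbol
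\[
\frac{(\xi_1,\delta\xi')\otimes(\xi_1,\delta\xi')}{\xi_1^2+\delta^2|\xi'|^2}.
\]
Hence $\Pi_\delta\to e_1\otimes e_1$ strongly as $\delta\to0$.

For any measurable $a$ on $B_0$ with $b_1\le1+a\le b_2$, Lemma~\ref{lem:inv} provides a unique solution of
\begin{align}\label{eq:F}
(I+a\Pi_\delta)\tilde F=a\,\delta^4(\nabla\Delta V_\delta)\circ Y_\delta ,
\end{align}
and it is bounded in $L^2(B_0)^3$ uniformly in $a$ and $\delta$. By Lemma~\ref{lem:green}(a), $|\G F|\le C_0$ on $\RR^3$, with $C_0$ independent of $a$ and $\delta$. We now fix a closed ball $B\supset B_0$ outside of which $Q_\delta\ge\sigma_0+C_0+1$.

For $\omega\in C(B)$ with $\omega\le\sigma_3+1$, let $a=b(c_*+\omega-Q_\delta)-1$, which vanishes on $B\setminus B_0$. Solve \eqref{eq:F} and set
\[
T_\delta\omega=\sigma_0+(\G F)\circ Y_\delta|_B .
\]
The map $T_\delta$ is continuous, and it is compact since $\G F$ is bounded in $H^3$.

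Suppose that $\omega=T_\delta\omega$, and define $U$ by the first formula in \eqref{eq:ansatz}. Then $U\circ Y_\delta=c_*+\omega-Q_\delta$ on $B$, and $U\le c_*-1$ outside $Y_\delta(B)$. Thus \eqref{eq:F} is the second formula in \eqref{eq:ansatz}. Moreover, $U\in H^3_{\rm loc}\subset C^{1,1/2}_{\rm loc}$. Schauder theory for \eqref{eq:profile}, viewed as a second order equation for $\Delta U$, gives $U\in C^{4,1/2}_{\rm loc}$. By Lemma~\ref{lem:green}(b), $U$ is an admissible profile for the conical datum of $c_*+\sigma_0+V_\delta$. It remains to find two fixed points for the same $\delta$.

\emph{Step 3: the limit $\delta\to0$.} We have
\[
T_\delta\omega(z)=\sigma_0+\int_{B_0}\K(Y_\delta(z),Y_\delta(\tilde z))\cdot\tilde F(\tilde z)\,d\tilde z .
\]
By Lemma~\ref{lem:green}(a), these kernels are uniformly bounded. For every $\eps>0$ they converge, uniformly on the set $\{|z'-\tilde z'|\ge\eps\}$, to
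\[
\K_*(z,\tilde z)=\kappa(r)e_1+k(0)\Big(0,\frac{z'-\tilde z'}{|z'-\tilde z'|}\Big).
\]
The associated operators $L^2(B_0)^3\to C(B)$ therefore converge in norm. The limit is compact, because $z\mapsto\K_*(z,\cdot)$ is continuous with values in $L^2(B_0)^3$. Consequently:
\begin{itemize}
\item[(i)] if $\delta_n\to0$, then every sequence $T_{\delta_n}\omega_n$ has a convergent subsequence.
\end{itemize}

Suppose in addition that $\omega_n\to\omega$ in $C(B)$. Then the coefficients $a_n$ converge uniformly to $a=b(c_*+\omega-Q)-1$. The Neumann series in Lemma~\ref{lem:inv} shows that $(I+a_n\Pi_{\delta_n})^{-1}$ converges strongly to $(I+a\,e_1\otimes e_1)^{-1}$. Hence
\[
\tilde F_n\to J\frac a{1+a}\,e_1=J\,m(\omega-Q)\,e_1\qquad\text{in }L^2(B_0)^3 .
\]
Since $\K_*\cdot e_1=\kappa(r)$, we obtain:
\begin{itemize}
\item[(ii)] if $\delta_n\to0$ and $\omega_n\to\omega$, then $T_{\delta_n}\omega_n$ converges to the constant function
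\[
T_0\omega:=\sigma_0+\kappa(r)J\int_{B_0}m(\omega-Q)\,dz .
\]
\end{itemize}

\emph{Step 4: degree theory.} For $i=1,2$ consider the disjoint bounded open sets
\[
O_i=\{\omega\in C(B):\ \sigma_i<\omega(0)<\sigma_{i+1},\ \|\omega-\omega(0)\|_{0,\infty}<1\}.
\]
The map $T_0$ takes values in the constants, and $\sigma-T_0\sigma=j(\sigma)-\sigma_0$ for constant $\sigma$ by \eqref{eq:PhiQ}. By \eqref{eq:signs}, $T_0$ has no fixed point on $\partial O_i$. The reduction property of the Leray-Schauder degree \cite[\S8]{Deim} gives $\deg(I-T_0,O_i,0)=\pm1$.

For small $\delta$, the homotopy $sT_\delta+(1-s)T_0$, $0\le s\le1$, has no fixed point on $\partial O_i$ either. Otherwise, by (i) and (ii), a sequence of such points with $\delta_n\to0$ would accumulate at a fixed point of $T_0$ on $\partial O_i$. Hence $T_\delta$ has a fixed point in $O_1$ and another one in $O_2$. \qed

\section{Non-uniqueness of weak solutions}\label{sec:5}

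We can now state the main result.

\begin{theorem}\label{thm:main}
Let (A1)--(A4) hold, and let $\varphi$ be a smooth periodic function, $1\le s<3/2$ and $\eps>0$. Then there is a bounded initial value $\phi_0$, smooth except at one point, with $\|\phi_0-\varphi\|_s<\eps$, which has two weak solutions $(\phi^1,\mu^1)$ and $(\phi^2,\mu^2)$ such that
\[
\liminf_{t\to0}\|\phi^1(t)-\phi^2(t)\|_{0,\infty}>0 .
\]
On some interval $(0,T)$, both $\phi^i$ are bounded, $\dt\phi^i\in L^1(L^2)$, and $\nabla\mu^i$ belongs to the weak Lebesgue space $L^{q,\infty}(0,T;L^p)$ for all $(p,q)$ in \eqref{eq:crit}.
\end{theorem}

We keep the normalization of Section~\ref{sec:4} and write \eqref{eq:ch1}--\eqref{eq:ch2} as
\[
\dt\phi+\Delta^2\phi=\N(\phi)+\F(\phi),
\]
where $\N(u)=-\div((b(u)-1)\nabla\Delta u)$ and $\F(u)=\div(b(u)f''(u)\nabla u)$. The linearization of $\N$ is
\begin{align}\label{eq:lin}
\N'(u)w=&-(b(u)-1)\Delta^2w-b''(u)\,w\,\nabla u\cdot\nabla\Delta u\\
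&-b'(u)\big(w\Delta^2u+\nabla w\cdot\nabla\Delta u+\nabla u\cdot\nabla\Delta w\big).\notag
\end{align}
Let $U$ be an admissible profile for $u^0$, with $U\le c_*-1$ for $|y|\ge R$, and let $u(x,t)=U(x/t^{1/4})$. Away from $x=0$, the function $u$ is smooth up to $t=0$, with initial value $u^0\le c_*-1$. By scaling, $|\nabla^kU|\le C(1+|y|)^{-k}$ for $k\le4$. The coefficients of $\N'(u(t))$ are supported in $\{|x|\le Rt^{1/4}\}$.

\subsection{The linearized problem}

For $0<\beta<3/8$ put $\theta=\beta+1/8$. Let $X_T$ be the space of functions $g$ on $\Omega\times(0,T)$ with finite norm
\[
\|g\|_X^2=\int_0^Tt^{-2\beta}\|g(t)\|_0^2\,dt,
\]
and let $X_\infty$ be the corresponding space on $\RR^3\times(0,\infty)$. We write $\D g(t)=\int_0^te^{-(t-s)\Delta^2}g(s)\,ds$ in the periodic case, and $\D_\infty g$ on $\RR^3$.

\begin{lemma}\label{lem:lin}
Let $\A g=\N'(u)\D_\infty g$. There is $\beta\in(0,3/8)$ such that $\A$ is bounded and $I-\A$ is invertible on $X_\infty$.
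\end{lemma}

\begin{proof}
Let $y=x/t^{1/4}$, $\tau=\log t$ and $G(y,\tau)=t\,g(x,t)$. Then $\|g\|_X$ is the norm of $e^{-\theta\tau}G$ in $L^2(\RR;L^2(\RR^3))$. The operator $\dt+\Delta^2$ turns into $\partial_\tau-L$, where $L=-\Delta^2+\frac14y\cdot\nabla$ and
\[
e^{\tau L}G=\big(e^{-(e^\tau-1)\Delta^2}G\big)(e^{\tau/4}\,\cdot\,),\qquad
\|\nabla^ke^{\tau L}G\|_0\le Ce^{-3\tau/8}(1-e^{-\tau})^{-k/4}\|G\|_0 .
\]
Let $\mathcal R(\lambda)=\int_0^\infty e^{-\lambda\tau}e^{\tau L}d\tau$. After a Fourier transform in $\tau$, the operator $\A$ acts as multiplication by $\N'(U)\mathcal R(\lambda)$ on the line $\operatorname{Re}\lambda=\theta$. By \eqref{eq:lin}, $\N'(U)=-a\Delta^2+\C$, where $a=b(U)-1$ and $\C$ is a third order operator with bounded, compactly supported coefficients.

Consider the strip $1/8<\operatorname{Re}\lambda<1/2$. If $G$ is a Schwartz function, then so is $Z=\mathcal R(\lambda)G$. Testing $(\lambda-L)Z=G$ with $\Delta^2Z$ gives
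\[
(\operatorname{Re}\lambda-\tfrac18)\|\Delta Z\|_0^2+\|\Delta^2Z\|_0^2=\operatorname{Re}\la G,\Delta^2Z\ra .
\]
By Lemma~\ref{lem:inv}, $I+a\Delta^2\mathcal R(\lambda)$ has a uniformly bounded inverse, which is analytic in $\lambda$.

The operators $\C e^{\tau L}$, $\tau>0$, have square integrable kernels that depend continuously on $\tau$, and their norms are integrable over $(0,\infty)$. Hence $\C\mathcal R(\lambda)$ is compact and analytic. By the Riemann-Lebesgue lemma, it tends to zero in norm as $|\operatorname{Im}\lambda|\to\infty$. The analytic Fredholm theorem \cite[Theorem~VI.14]{RS} now shows that $I-\N'(U)\mathcal R(\lambda)$ is invertible in the strip, except on a discrete set. We choose $\theta$ such that the line $\operatorname{Re}\lambda=\theta$ misses this set. The inverse is bounded on that line, and Plancherel's theorem gives the claim.
\end{proof}

We fix this $\beta$. For $t\le1$ we use the scaled norms
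\[
|w|_{k,t}=\sum_{j\le k}t^{j/4-3/8}\|\nabla^jw\|_0,
\]
which are the $H^k$ norms of $w(t^{1/4}\,\cdot\,)$ on $t^{-1/4}\Omega$. Sobolev inequalities hold in these norms with constants independent of $t$, and $\|g\|_X^2=\int_0^Tt^{-2\theta}|tg|_{0,t}^2\,dt/t$.

For $w=\D g$, testing with $t^{-2\beta}\Delta^2w$ gives
\begin{align}\label{eq:energy}
\tfrac12t^{-2\beta}\|\Delta w(t)\|_0^2+\int_0^ts^{-2\beta}\|\Delta^2w\|_0^2\,ds\le\int_0^ts^{-2\beta}\la g,\Delta^2w\ra\,ds .
\end{align}
We combine this with $\|w(t)\|_0\le\int_0^t\|g\|_0\,ds$, Hardy's inequality and interpolation, and obtain, uniformly in $T\le1$,
\begin{align}\label{eq:maxreg}
\sup_{t\le T}t^{-2\theta}|w|_{2,t}^2+\int_0^Tt^{-2\theta}|w|_{4,t}^2\,\frac{dt}t\le C\|g\|_X^2 .
\end{align}

\subsection{Localization}

Let $0<\rho<1/8$. Let $\chi$ be a smooth cut-off function with $\chi=1$ for $|x|\le2\rho$ and $\chi=0$ for $|x|\ge3\rho$, and define the periodic functions
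\[
\phi_0=\chi u^0+(1-\chi)\varphi,\qquad \psi=\chi u+(1-\chi)\varphi .
\]
Then
\begin{align}\label{eq:psi}
|\nabla^k\psi|\le C(|x|+t^{1/4})^{-k}\qquad\text{in }\Omega\times(0,1],\quad k\le4 .
\end{align}

\begin{lemma}\label{lem:loc}
For small $T$ there is $g\in X_T$ such that $\phi=\psi+\D g$ defines a weak solution of \eqref{eq:ch1}--\eqref{eq:ch2} with $\phi(0)=\phi_0$.
\end{lemma}

\begin{proof}
We assume $RT^{1/4}\le\rho$ and write $o(1)$ for quantities that tend to zero with $T$, operators being measured in the norm of $X_T$. Let
\[
\A_1g=\N'(u)\D g,\qquad \A_2g=-(b(\phi_0)-1)\Delta^2\D g .
\]
In $\Omega$, the function $\A_1g$ is supported in $\{|x|\le\rho\}$, and $\A_2g$ in $\{|x|\ge2\rho\}$.

\emph{Step 1: $I-\A_1-\A_2$ has a right inverse $\B$ that is bounded uniformly for small $T$.} Extend $g\in X_T$ by zero to $\RR^3\times(0,\infty)$, apply $(I-\A)^{-1}=I+\A(I-\A)^{-1}$, and restrict the result to $t<T$. The function obtained is supported in $\overline\Omega$, and we call it $\B_1g\in X_T$. The values of $\A g$ for $t<T$ depend only on those of $g$ for $t<T$. Therefore $(I-\A)\B_1=I$ on $X_T$.

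For $|x|\ge\rho$, all derivatives of $P$ are $O(t^N(1+|x|)^{-N})$ for every $N$, while the coefficients of $\N'(u)$ are $O(1/t)$. Sources at distance at least $\rho$ from the ball $\{|x|\le\rho\}$ thus contribute $o(1)$. This applies to the periodic copies of $\Omega$ and to the support of $\A_2g$, and so
\[
\A_1-\A=o(1),\qquad \A_1\A_2=o(1).
\]
By \eqref{eq:energy} and Lemma~\ref{lem:inv}, $I-\A_2$ has a uniformly bounded inverse. Hence
\[
(I-\A_1-\A_2)(I-\A_2)^{-1}\B_1=(I-\A_1)\B_1-\A_1\A_2(I-\A_2)^{-1}\B_1=I+o(1),
\]
and a Neumann series yields $\B$.

\emph{Step 2: the remainder.} The function $\phi=\psi+\D g$ solves the equation if and only if $(I-\A_1-\A_2)g=\mathcal Q(g)$, where
\[
\mathcal Q(g)=\N(\psi+\D g)+\F(\psi+\D g)-\dt\psi-\Delta^2\psi-(\A_1+\A_2)g .
\]
The residual $\N(\psi)-\dt\psi-\Delta^2\psi$ vanishes for $|x|\le2\rho$ and is bounded elsewhere. By \eqref{eq:psi}, $\|\F(\psi)\|_0\le Ct^{-1/8}$. Since $\beta<3/8$, it follows that $\|\mathcal Q(0)\|_X=o(1)$.

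For $|x|\le2\rho$ we have $\N'(\psi)=\N'(u)$. For $|x|\ge2\rho$, the lower order coefficients of $\N'(\psi)$ are bounded, and $b(\psi)-b(\phi_0)=O(t)$. By \eqref{eq:maxreg}, $\|\nabla^j\D g\|_X\le CT^{1-j/4}\|g\|_X$ for $j\le4$. Therefore
\[
\N'(\psi)\D=\A_1+\A_2+o(1).
\]

By \eqref{eq:psi}, the rescaled functions $\psi(t^{1/4}\,\cdot\,,t)$ are uniformly bounded in $W^{4,\infty}$. We use \eqref{eq:lin} together with the embeddings $H^2\subset L^\infty\cap W^{1,6}$ and $H^4\subset W^{3,3}$. For $|w_1|_{2,t},|w_2|_{2,t}\le1$ this gives
\begin{align*}
\big|t\,(\N'(\psi+w_1)-\N'(\psi))w\big|_{0,t}&\le\varpi(|w_1|_{2,t})\,|w|_{4,t}+C|w_1|_{4,t}|w|_{2,t},\\
\big|t\,(\F(\psi+w_1)-\F(\psi+w_2))\big|_{0,t}&\le Ct^{1/2}|w_1-w_2|_{2,t},
\end{align*}
where $\varpi$ is a modulus of continuity determined by $b\in C^2$. On the unit ball of $X_T$ we have $|\D g|_{2,t}\le CT^\theta$. By \eqref{eq:maxreg}, the Lipschitz constant of $\mathcal Q$ on this ball is thus at most $C\varpi(CT^\theta)+CT^\theta+CT^{1/2}+o(1)=o(1)$.

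\emph{Step 3: conclusion.} For small $T$, the map $\B\mathcal Q$ is a contraction of the unit ball, and its fixed point $g$ solves $(I-\A_1-\A_2)g=\mathcal Q(g)$. By \eqref{eq:maxreg}, $\D g\in L^\infty(H^2)\cap L^2(H^4)$, and by \eqref{eq:psi}, $\|\psi\|_3^2\le Ct^{-3/4}$. So $\phi$ is bounded and lies in $L^2(H^3)$. It follows that $\mu=-\Delta\phi+f'(\phi)\in\QQ$ and $\dt\phi=\div(b(\phi)\nabla\mu)\in L^2(H^{-1})$. Finally, $\phi(t)\to\phi_0$ in $L^2$ as $t\to0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main} and consequences}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $U^1\neq U^2$ be the admissible profiles of Theorem~\ref{thm:profiles}, with common datum $u^0$. Choose $\chi$ with $|\nabla^k\chi|\le C\rho^{-k}$. Then $\phi_0-\varphi$ is supported in $\{|x|\le3\rho\}$, and $|\nabla^k(\phi_0-\varphi)|\le C|x|^{-k}$ for $k\le2$, with $C$ independent of $\rho$. As $\rho\to0$, it therefore tends to zero in $W^{2,p}$ for $p<3/2$, and hence in $H^s$. We fix $\rho$ such that $\|\phi_0-\varphi\|_s<\eps$.

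Lemma~\ref{lem:loc} provides weak solutions $\phi^i=\psi^i+w^i$ with the same initial value $\phi_0$, and Lemma~\ref{lem:weak} continues them for all times. By \eqref{eq:maxreg}, $\|w^i(t)\|_{0,\infty}\le Ct^\theta$ for small $t$. Thus, for every $y\in\RR^3$,
\[
\phi^1(t^{1/4}y,t)-\phi^2(t^{1/4}y,t)\to U^1(y)-U^2(y)\qquad\text{as }t\to0 .
\]
For $(p,q)$ as in \eqref{eq:crit}, the bound \eqref{eq:psi} gives $\|\psi^i\|_{3,p}\le Ct^{-1/q}$. Together with the equation for $u$, it also gives $\|\dt\psi^i\|_0\le Ct^{-5/8}$. Moreover, $\dt w^i\in L^2(L^2)$ and $w^i\in L^\infty(H^2)\cap L^2(H^4)\subset L^{8/3}(W^{3,3})$. Since $q\le8/3$, the regularity statements follow.
\end{proof}

Combining Theorems~\ref{thm:ws}, \ref{thm:32} and \ref{thm:main}, we obtain a complete answer for mobilities that vary only on a bounded range.

\begin{corollary}
Let (A1)--(A3) hold, let $b'$ have compact support, and let $s\ge1$. Weak solutions are unique on some initial time interval for every $\phi_0\in H^s$ if and only if $b$ is constant or $s\ge3/2$.
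\end{corollary}

\begin{remark}
The solutions of Theorem~\ref{thm:main} satisfy $\dt\phi^i\in L^1(L^2)$ and $\mu^i\in L^2(W^{1,p})$ for all $p<3$. The exponent $3$ in \cite[Theorem~7]{BEHL} therefore cannot be lowered, and neither can $q$ in \eqref{eq:crit}. For the same reason, the second assertion of Theorem~\ref{thm:stab} is false without \eqref{eq:crit}.
\end{remark}

\begin{remark}
Neither a large variation of $b$ nor large values of $\phi$ are needed. Assumption (A4) allows $\|b-1\|_{0,\infty}$ to be arbitrarily small. If $U$ is a profile for $b$, then $\bar c+\eps U$ is one for $b((\,\cdot-\bar c)/\eps)$; in Section~\ref{sec:5}, the margin $1$ in $U\le c_*-1$ can be replaced by any positive number. Taking $\varphi=\bar c$, we obtain smooth mobilities for which two different solutions stay in a prescribed interval around $\bar c$ for a short time. Only the values of $f$ on this interval matter. Short-time uniqueness thus also fails, for suitable non-degenerate mobilities, in the case of the logarithmic potential.
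\end{remark}

\section{Discussion}

We have shown that, in three dimensions, a concentration dependent mobility can destroy the uniqueness of weak solutions, even if it is smooth and almost constant. This contrasts with the two-dimensional result of \cite{CGGG}, and also with the case of constant mobility. The threshold is the scale invariant one, both for the initial values and for the chemical potential. We did not revisit the discretization of \cite{BEHL}. Our result shows, however, that the regularity assumptions behind error estimates of that kind cannot be reduced to those of a weak solution, since one sequence of approximations cannot converge to two different limits.

Two questions are not settled here. First, we do not know whether uniqueness fails for \emph{every} non-constant mobility satisfying (A2). Our construction uses that $b$ is constant on a half-line. Second, our initial values have a point singularity. Whether smooth initial values can lose regularity, and subsequently uniqueness, at a later time remains open.

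\appendix

\section{Proof of Lemma~\ref{lem:kernel}}

The oscillation of biharmonic heat kernels has been studied in detail, see e.g.\ \cite{FGG}. We give a direct proof of what we need. The function $\Gamma$ is an even, real analytic Schwartz function with $\int\Gamma=1$, $\int r^2\Gamma=0$ and $\Gamma''\ge\Gamma''(0)$, where $\Gamma''(0)<0<\Gamma(0)$. Integration by parts in its definition gives
\[
\Gamma'''=\tfrac r4\,\Gamma,
\]
from which we obtain
\begin{align}\label{eq:lyap}
\big(\tfrac12(\Gamma'')^2-\tfrac r4\Gamma\Gamma'+\tfrac18\Gamma^2\big)'=-\tfrac r4(\Gamma')^2,\qquad
\big(\Gamma\Gamma''-\tfrac12(\Gamma')^2\big)'=\tfrac r4\Gamma^2 .
\end{align}
Since $\int r^2\Gamma=0$, there is a first positive zero $r_*$ of $\Gamma$, and $\Gamma'(r_*)\le0$. Suppose that $\Gamma'(r_*)$ and $\Gamma''(r_*)$ were both non-negative, or both non-positive. By the differential equation, $|\Gamma|$ would then be non-decreasing on $[r_*,\infty)$, which is impossible. Hence $\Gamma'(r_*)<0<\Gamma''(r_*)$.

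(a) The positive critical points of $\Gamma''$ are the zeros of $\Gamma$. By the first identity in \eqref{eq:lyap}, $|\Gamma''|$ decreases strictly along them. Since $\Gamma''$ tends to zero, $\Gamma''<\Gamma''(r_*)$ on $(r_*,\infty)$. For $0\le a<r$, the differential equation and an integration by parts give
\[
S(r)-S(a)=8\,\frac{\Gamma''(r)-\Gamma''(a)}r+8\int_a^r\frac{\Gamma''(s)-\Gamma''(a)}{s^2}\,ds .
\]
The choice $a=r_*$ shows that $S<S(r_*)$ on $(r_*,\infty]$. The choice $a=0$ shows that $S\ge0$ on $[0,\infty)$. Since $S$ is odd and strictly increasing on $[0,r_*]$, (a) follows.

(b) Let $r_0\in(0,r_*)$ be the first positive zero of $\Gamma''$, so that $\Gamma'(r_0)<0$. By the second identity in \eqref{eq:lyap}, $|\Gamma'|$ decreases strictly along the positive zeros of $\Gamma''$. The odd function $S''=2\Gamma'$ therefore attains its minimum only at $r_0$. Moreover, $S''''(r_0)=\frac{r_0}2\Gamma(r_0)>0$.

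(c) On $(0,r_*)$ we have $(r\Gamma''-\Gamma')'=r\Gamma'''>0$. Hence $\Gamma_3'=-(r\Gamma''-\Gamma')/(2\pi r^2)<0$ on $(0,r_*]$. \qed

\end{document}
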